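# Uniqueness and mean-field limit through default cascades in a systemic risk model with common noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hambly and Søjmark proved uniqueness and a law of large numbers for a mean-field model of systemic risk in which contagion is smoothed by a $W^{1,1}_0$ kernel. They left open the case of instantaneous contagion, where a positive fraction of the system can default at once. We settle this case when the volatilities depend only on time and the common noise is non-degenerate. For every contagion strength, every integrable initial law and every Lipschitz mean-field drift, the physical solution is strong and pathwise unique, and the particle system converges to it in probability. For the basic model, under a condition on the initial density, we obtain the optimal rate $N^{-1/2}$, valid through and after cascades.

## 1. Introduction

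### 1.1 The model

Fix an arbitrary $T<\infty$. Time runs over $[0,T)$. Let $\mathcal M$ be the set of sub-probability measures on $[0,\infty)$ with finite first moment, with metric
$$d(\mu,\mu')=\int_{-1}^\infty|\mu(x,\infty)-\mu'(x,\infty)|\,dx .$$
This is the metric $d_0$ of [HS]. A *flow* is a càdlàg map $[0,T)\to\mathcal M$.

A *kernel* is a probability measure $\kappa$ on $[0,\infty)$ with no atom except possibly at $0$. We write $\kappa_0=\kappa(\{0\})$ and $(\kappa*L)_t=\int_{[0,t]}L_{t-s}\,\kappa(ds)$.

The model is
$$
\begin{aligned}
X_t&=\xi+\int_0^t b(s,X_s,\nu)\,ds+\int_0^t\sigma(s)\,dW_s+\int_0^t\sigma_0(s)\,dW^0_s-\int_{[0,t]}\alpha(s)\,d(\kappa*L)_s,\\
\tau&=\inf\{t\ge0:X_t\le0\},\qquad \nu_t=\mathsf P(X_t\in\cdot\,,\ t<\tau),\qquad L_t=\mathsf P(\tau\le t).
\end{aligned}\tag{1}
$$
Here $L_{0-}=0$, $X_{0-}=\xi$, and $\tau=T$ if there is no default. The initial value $\xi$, the Brownian motion $W$ and the pair $(W^0,\nu)$ are independent. The symbol $\mathsf P$ averages over $(\xi,W)$ with $(W^0,\nu)$ frozen, and $\mathbb P$ denotes the full probability.

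A *solution* is a random flow $\nu$ that satisfies (1) almost surely and is adapted to some filtration in which $W^0$ is a Brownian motion. Filtrations satisfy the usual conditions. Following [DIRT], a solution is *physical* if, almost surely for all $t$,
$$L_t-L_{t-}=\inf\{x>0:\ \mathsf P(\tau\ge t,\ X_{t-}\le\alpha(t)\kappa_0x)<x\}.\tag{2}$$
This is automatic if $\kappa_0=0$. For $\kappa_0>0$, uniqueness can fail without it [HLS].

We assume the following.

* **(A1)** $\xi>0$ and $\mathsf E\xi<\infty$.
* **(A2)** $\sigma,\sigma_0$ are Borel with values in a compact subset of $(0,\infty)$, and $\alpha\ge0$ is Lipschitz.
* **(A3)** $\kappa=\kappa_0\delta_0+k(s)\,ds$ with $k\in L^2(0,T)$.
* **(A4)** $b$ is Borel, $b(\cdot,0,0)$ is bounded, and for some $\lambda\ge0$ and some finite measure $m$,
$$|b(t,x,\nu)-b(t,x',\nu')|\le\lambda|x-x'|+\int_{[0,t]}d(\nu_{t-s},\nu'_{t-s})\,m(ds).$$

No monotonicity of $b$ is assumed. Condition (A4) covers the herding drift $\pi(\langle\nu_t,\mathrm{Id}\rangle+\gamma L_t-x)$ of [HS], with $\pi,\gamma$ constant. It also covers their smoothed contagion term $\tilde\alpha(t,x,\nu_t)(\mathfrak K'*L)_t\,dt$, for bounded Lipschitz $\tilde\alpha$. The *basic model* is the case where $b=b(t)$ and $\alpha$ is a positive constant.

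The *particle system* has starting points $\xi_i^N>0$ and weights $p_i^N>0$ that sum to one. These are jointly independent of the independent Brownian motions $W^0,W^1,\dots$. The system is (1)–(2) with $(\xi_i^N,W^i)$ in place of $(\xi,W)$, a kernel $\kappa^N$ in place of $\kappa$, and $\mathsf P$ replaced by the weighted average over $i$. Thus
$$\nu^N_t=\sum_{i\le N} p_i^N1_{t<\tau_i}\delta_{X^i_t},\qquad L^N_t=\sum_{i\le N}p^N_i1_{\tau_i\le t},$$
and (2) is the usual cascade rule. The system is uniquely solvable, since between defaults it is a Lipschitz equation.

### 1.2 Previous results

**Smoothed contagion.** Hambly and Søjmark [HS, Theorems 2.4, 2.6, 2.7] prove uniqueness and convergence in law for kernels with a $W_0^{1,1}$ density and sub-Gaussian initial laws with an $L^2$ density. In their Section 2.3.1 they point out that uniqueness, and hence convergence, is unknown for $\kappa=\delta_0$ with common noise.

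**Instantaneous contagion with common noise.** Ledger and Søjmark [LS2] show that subsequential limits of the particle system are physical solutions. Hambly, Petronilia, Reisinger, Rigger and Søjmark [HPRRS] obtain solutions as subsequential limits of the smoothed model. For the basic model, a strong physical solution is constructed in [HPRRS]; see also [LS3]. Global uniqueness is proved in [LS1] in the *weak feedback regime* $\alpha\|V\|_\infty<1$, where $V$ is the initial density. This condition rules out jumps. If it is violated, jumps can occur with positive probability [LS2, LS3], and I know of no earlier global uniqueness result in that case.

**Instantaneous contagion without common noise.** Uniqueness of physical solutions was conjectured in [HLS]. For constant coefficients it is proved, under conditions on the initial density, by Delarue, Nadtochiy and Shkolnikov [DNS], Mustapha and Shkolnikov [MS], Muñoz [Mu], and Blore and Hambly [BH]. Blore, Flynn and Hambly [BFH] obtain the rate $N^{-1/2}$ and a central limit theorem under weak feedback.

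### 1.3 New results

**Theorem 1.** *Assume (A1)–(A4).*

*(a) There is a physical solution $\nu$ adapted to the filtration of $W^0$. Every physical solution, in any filtration, equals $\nu$ almost surely. For each $t>0$, $\nu$ is almost surely continuous at $t$.*

*(b) Suppose that $\kappa^N\to\kappa$ weakly and that, in probability, $\max_ip_i^N\to0$ and $\sum_ip_i^N\delta_{\xi_i^N}\to\mathrm{Law}(\xi)$ in the Wasserstein distance $W_1$. Then, in probability,*
$$d(\nu^N_t,\nu_t)\to0\quad\text{for each }t\in(0,T),\qquad\int_0^Td(\nu_t^N,\nu_t)\,dt\to0 .$$
*The same holds if $\nu^N$ is the physical solution of (1) for kernels $\kappa^N\to\kappa$ that each satisfy (A3).*

*(c) In the basic model, uniqueness holds path by path. For almost every realisation of the common noise, the deterministic problem (1)–(2) has exactly one solution. Its loss is minimal among all solutions of (1).*

In particular, the limits $N\to\infty$ and "delay $\to0$" may be taken in either order or at any relative speed.

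**Theorem 2.** *Consider the basic model under (A1)–(A4), with $\kappa^N=\kappa$, $p_i^N=1/N$, and $\xi_i^N$ independent copies of $\xi$. Suppose that $\xi$ has a bounded density $V$ with $\limsup_{x\downarrow0}V(x)<1/\alpha$. Then*
$$\sup_{0<t<T}\mathbb E|L_t^N-L_t|\le CN^{-1/2},$$
*where $C$ is independent of $N$ and $\kappa$.*

Here $\alpha\|V\|_\infty$ may be arbitrarily large, so jumps are allowed. The exponent cannot be improved: if $\kappa[0,t]=0$, then $NL_t^N$ is conditionally binomial.

**Scope.** Compared with [HS], Theorem 1 allows instantaneous contagion, removes the smoothness of the kernel and the density and Gaussian tail assumptions, and gives convergence in probability. For smooth kernels, [HS] allows some features not treated here:

* volatility depending on $x$;
* a correlation that depends on $\nu$ or vanishes;
* coefficients that are only locally or piecewise Lipschitz.

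Our uniqueness statement concerns the McKean–Vlasov formulation (1), which is the standard one when $L$ can jump.

**Method.** We move the non-monotone part of the drift into the common noise path $z$. Every physical solution is then squeezed between the minimal solutions driven by $z-\varepsilon$ and $z+\varepsilon$ (Section 3). Quasi-invariance of Wiener measure closes this gap (Section 4). The obstacle is that a constant is not a Cameron–Martin shift; Lemma 4 overcomes it for every initial law. Finally, we prove pathwise uniqueness for the discontinuous, path-dependent equation satisfied by $z$ (Section 5).

Minimal solutions and shifts of the initial condition come from [CRS], the use of Tarski's theorem from [LS3], and trapping between perturbed solutions from [HLS]. Combining comparison with Girsanov's theorem is classical; see for example [GP].

## 2. A monotone deterministic problem

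Let $\mathcal C=C[0,T]$ with norm $\|\cdot\|$, and let $\|x\|_t=\sup_{s\le t}|x_s|$. Put
$$\Phi(\mu)=\int(1+x)\,\mu(dx)=d(\mu,0),\qquad d^+(\mu,\mu')=\int_{-1}^\infty\big(\mu(x,\infty)-\mu'(x,\infty)\big)^+dx .$$
Then $d(\mu,\mu')+\Phi(\mu)-\Phi(\mu')=2d^+(\mu,\mu')$.

### 2.1 Reduction

Replace $X_t$ by $e^{\lambda t}X_t$, and $\nu_t$ by its image under this dilation. This leaves $\tau$ and $L$ unchanged and changes $d$ by bounded factors. Rename $e^{\lambda t}\sigma$, $e^{\lambda t}\sigma_0$, $e^{\lambda T}m$ as $\sigma,\sigma_0,m$. Put $a(t)=e^{\lambda t}\alpha(t)$ and $\bar a=\sup a$.

The new drift is $\tilde b(t,x,\cdot)=e^{\lambda t}b(t,e^{-\lambda t}x,\cdot)+\lambda x$. It is nondecreasing and $2\lambda$-Lipschitz in $x$. As a function of the new flow, it satisfies the bound in (A4). Define
$$w=\xi+\int_0^\cdot\sigma\,dW,\qquad\zeta=\int_0^\cdot\sigma_0\,dW^0,\qquad\beta(t,x,\nu)=\tilde b(t,x,\nu)+\int_{[0,t]}\Phi(\nu_{t-s})\,m(ds).$$
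Let $\Pi$ and $\mathbb W$ be the laws of $w$ and $\zeta$ on $\mathcal C$. After integration by parts, (1) becomes
$$X_t=w_t+z_t+\int_0^t\beta(s,X_s,\nu)\,ds-a(t)(\kappa*L)_t,\tag{3}$$
evaluated at $z=Z$, where
$$Z_t=\zeta_t+\int_0^tg_s\,ds,\qquad g_t=a'(t)(\kappa*L)_t-\int_{[0,t]}\Phi(\nu_{t-s})\,m(ds).\tag{4}$$

Let $K=2\max(\lambda,m[0,T])$. The identity for $d^+$ and Fubini's theorem give, for all paths $x,x'$ and flows $\nu,\nu'$,
$$\int_0^t\big[\beta(s,x_s,\nu)-\beta(s,x'_s,\nu')\big]ds\le K\int_0^t\big[(x_s-x'_s)^++d^+(\nu_s,\nu'_s)\big]ds.\tag{5}$$
In the basic model we take $\lambda=0$ and $m=0$, so $K=0$ and $Z=\zeta$.

### 2.2 The problem with a frozen path

Let $Q$ be any law on $\mathcal C$ with finite first moment, $\kappa$ any kernel, and $z\in\mathcal C$. A *solution for $(Q,\kappa,z)$* is a solution of (3) with $w\sim Q$ under $\mathsf P$, and with $\tau,\nu,L$ defined as in (1). Here $X_{0-}=w_0+z_0$.

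Given the flow, $X$ is a Borel function of $w$. A solution can therefore be realised on any space carrying $w$.

Write $U_t=(1+X_t^+)1_{t<\tau}$. Since $\nu_t(x,\infty)=\mathsf P(U_t>1+x)$ for $x>-1$, two solutions on the same space satisfy
$$\Phi(\nu_t)=\mathsf EU_t,\qquad d^+(\nu_t,\nu'_t)\le\mathsf E(U_t-U'_t)^+,\qquad|L_t-L_t'|\le d(\nu_t,\nu_t')\le\mathsf E|U_t-U'_t|.\tag{6}$$

We have $X_t=X_{t-}-a(t)\kappa_0(L_t-L_{t-})$. Define
$$A_t(\ell)=\{\tau<t\}\cup\{X_{t-}\le a(t)\kappa_0(\ell-L_{t-})\},\qquad\hat L_t=\inf\{\ell>L_{t-}:\mathsf P(A_t(\ell))<\ell\}.$$
Then $A_t(L_t)=\{\tau\le t\}$, and (2) says that $L=\hat L$. Call a solution *admissible* if $L\le\hat L$. Equivalently,
$$\mathsf P(A_t(\ell))\ge\ell\qquad\text{whenever }L_{t-}\le\ell\le L_t.\tag{7}$$

For a $[0,T]$-valued random variable $\theta$, let $X[\theta,z]$ solve (3) with $L_t=\mathsf P(\theta\le t)$ and $\nu_t=\mathsf P(X_t^+\in\cdot\,,t<\theta)$. The relations (6) still hold with $\theta$ in place of $\tau$. By (5) and (6), Picard iteration converges in the norm $\mathsf E\|\cdot\|$ to a unique solution and preserves order. Hence
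$$\theta\le\theta',\ z\le z'\quad\Longrightarrow\quad X[\theta',z']\ge X[\theta,z]+z'-z.\tag{8}$$
Gronwall's lemma gives
$$\|X[\theta,z]\|_t\le C\big(1+\|w\|+\mathsf E\|w\|+\|z\|_t\big),\tag{9}$$
with $C$ independent of $\theta,Q,\kappa,z$. For the coupled system (3)–(4), the same argument gives
$$|g_t|\le C\big(1+\mathsf E\|w\|+\|\zeta\|_t\big).\tag{10}$$

**Lemma 1.** *For each $(Q,\kappa,z)$ there is an admissible solution whose default time $\tau$ has the following property:*
$$X[\theta,z]>0\ \text{on }[0,\theta)\ \text{a.s.}\quad\Longrightarrow\quad\theta\le\tau\ \text{a.s.}\tag{11}$$
*In particular, it has the largest default time, and the smallest loss, among all solutions.*

*Proof.* The $[0,T]$-valued random variables modulo null sets form a complete lattice. By (8), the map sending $\theta$ to the hitting time of $(-\infty,0]$ by $X[\theta,z]$ preserves order. Tarski's theorem gives a greatest fixed point $\tau$, and it satisfies (11). Fixed points are exactly the solutions. So this solution, as a function of $w$, does not depend on the underlying space.

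Suppose that (7) fails at $(t,\ell)$. Choose $\delta>0$ and a compact set $\mathcal K\subset\mathcal C$ such that
$$A=\{\tau<t\}\cup\{X_{t-}\le a(t)\kappa_0(\ell-L_{t-})+\delta\}\cup\{w\notin\mathcal K\}$$
has $\mathsf P(A)<\ell$. Put $\theta=\tau\wedge t$ on $A$, and $\theta=t+\varepsilon$ off $A$. Then $X[\theta,z]=X$ on $[0,t)$, and $X[\theta,z]_t>\delta$ off $A$.

On $[t,t+\varepsilon)$ the loss equals $\mathsf P(A)$, whatever the value of $\varepsilon$. The set $\mathcal K$ is equicontinuous, and by (9) the drift is bounded for $w\in\mathcal K$. So $X[\theta,z]>0$ on $[0,\theta)$ if $\varepsilon$ is small. By (11), $L_t\le\mathsf P(A)<\ell$, a contradiction. ∎

For $Q=\Pi$ and the kernel $\kappa$ of (A3), denote this solution by $X^z,\tau^z,\nu^z,L^z,U^z$.

## 3. Comparison and stability

The next lemma compares two solutions from a time $t_0$ onwards, outside an exceptional event $\mathcal N$.

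**Lemma 2.** *Let $X$ be an admissible solution for $(Q,\kappa,z)$, and let $X'$ be any solution for $(Q',\kappa',z')$ on the same space. Fix $0\le t_0\le t_1<T$, an event $\mathcal N$, and numbers*
$$\eta\ge\mathsf P(\mathcal N),\qquad\gamma\ge\mathsf E\big[(1+\|X'\|)1_{\mathcal N}\big],\qquad\delta>0.$$
*Let $D<\infty$ bound $(X'_s-X_s)^++d^+(\nu'_s,\nu_s)$ for all $s$, off $\mathcal N$. Put*
$$\vartheta=\sup_{r\le T}\big(\kappa[0,r]-\kappa'[0,r]\big)^+,\qquad\omega=\sup_{s<t_0}(L_s-L'_s)^+\cdot\sup_{t_0\le r\le T}\kappa\big((r-t_0,r]\big),$$
*with $\omega=0$ if $t_0=0$. Assume that, off $\mathcal N$:*

*(i) $\tau<t_0$ implies $\tau'\le t_0$;*

*(ii) for all $t\in[t_0,t_1]$,*
$$(w+z)_t-(w'+z')_t\ \ge\ a(t)\kappa[0,t]\,\eta+\bar a(\vartheta+\omega)+K(\gamma t+Dt_0)+\delta .$$

*Then for $t\in[t_0,t_1]$ we have $\hat L_t\le L'_t+\eta$, and $U'_t\le U_t$ off $\mathcal N$. If $t>t_0$, then also $U'_{t-}\le U_t$ off $\mathcal N$.*

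By (5), (9) and Gronwall's lemma, a finite $D$ exists whenever $\|w-w'\|$ is bounded off $\mathcal N$.

*Proof.* All pathwise statements below hold off $\mathcal N$. Call $t\in[t_0,t_1]$ *ordered* if $X'\le X$ on $[t_0,t)$. The time $t_0$ is ordered, and so is the supremum of the ordered times.

Let $t$ be ordered. By (i), $U'_s\le U_s$ for $s\in[t_0,t)$. For such $s$, therefore, $L_s\le L'_s+\eta$ and $d^+(\nu'_s,\nu_s)\le\gamma$. Also $\tau<t$ implies $\tau'\le t$, so $L_{t-}\le L'_t+\eta$.

Take $r\in[t,t_1]$. By (5), the drift integral of $X'$ up to time $r$ exceeds that of $X$ by at most $K(Dt_0+\gamma r+D(r-t))$. Since $(\kappa*L')_r=\int_{[0,r]}\kappa[0,r-s]\,dL'_s$, we have $\kappa*L'\le\kappa'*L'+\vartheta$. Split the time argument of $L-L'$ into $\{r\}$, $[t_0,t)$, $[0,t_0)$ and $[t,r)$. This gives
$$(\kappa*L)_r-(\kappa'*L')_r\le\vartheta+\kappa_0(L_r-L'_r)+\kappa((0,r])\,\eta+\omega+\kappa((0,r-t]).$$
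Together with (ii), these bounds yield
$$X'_r-X_r\le a(r)\kappa_0(L_r-L'_r-\eta)-\delta+KD(r-t)+\bar a\,\kappa((0,r-t]).\tag{12}$$

At $r=t$, this reads
$$X'_t\le X_{t-}-a(t)\kappa_0(L'_t+\eta-L_{t-})-\delta.\tag{13}$$
For $\ell$ slightly larger than $L'_t+\eta$, it follows that $A_t(\ell)\subset\{\tau'\le t\}\cup\mathcal N$, and so $\mathsf P(A_t(\ell))<\ell$. Hence $L_t\le\hat L_t\le L'_t+\eta$.

Now (12) gives $X'_t\le X_t-\delta$, so $U'_t\le U_t$. The right side of (12) is deterministic and right-continuous in $r$. Thus, if $t<t_1$, some later time is ordered. It follows that every $t\in[t_0,t_1]$ is ordered.

Finally, let $t>t_0$. Taking left limits in (13) gives the same inequality with $X'_{t-}$ and $L'_{t-}$ in place of $X'_t$ and $L'_t$. Each of $\tau<t$ and $X'_{t-}<0$ implies $\tau'<t$. The preceding argument therefore gives $L_t\le L'_{t-}+\eta$. Hence $X'_{t-}\le X_t-\delta$, and so $U'_{t-}\le U_t$. ∎

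We will often use the case $t_0=0$, $\mathcal N=\emptyset$, $w=w'$, $\kappa=\kappa'$. For admissible $X$, it says
$$z'<z\text{ on }[0,t]\quad\Longrightarrow\quad\hat L_t\le L'_t,\quad U'_t\le U_t,\quad\text{and, if }t>0,\quad U'_{t-}\le U_t.\tag{14}$$

Define the monotone limits
$$\overline\Phi_t(z)=\lim_{\varepsilon\downarrow0}\Phi(\nu_t^{z+\varepsilon}),\qquad\underline\Phi_t(z)=\lim_{\varepsilon\downarrow0}\Phi(\nu_t^{z-\varepsilon}),\qquad\overline L_t(z)=\lim_{\varepsilon\downarrow0}L_t^{z+\varepsilon}.$$
Let $\mathcal D\subset\mathcal C$ be countable and dense. By (14),
$$\overline\Phi_t(z)=\inf\{\Phi(\nu^y_t):y\in\mathcal D,\ y>z\text{ on }[0,t]\},$$
and similar formulas hold for $\underline\Phi$ and $\overline L$. So all three are jointly Borel in $(t,z)$. They depend only on $z|_{[0,t]}$, and they are monotone in it.

Let $\mathcal T(z)=\{t\in(0,T):\underline\Phi_t(z)=\overline\Phi_t(z)\}$. Call $z$ **good** if $\mathcal T(z)$ has full Lebesgue measure. By monotonicity,
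$$U_t^{z\pm\varepsilon}\to U^z_t\quad\text{a.s. and in }L^1\text{ as }\varepsilon\downarrow0,\qquad\text{for }t\in\mathcal T(z).\tag{15}$$

**Proposition 3.** *Let $z$ be good.*

*(a) $X^z$ is the only admissible solution for $(\Pi,\kappa,z)$. It is physical, and $\nu^z$ is continuous at each $t\in\mathcal T(z)$.*

*(b) Let $Q^n\to\Pi$ in $W_1$, $\kappa^n\to\kappa$ weakly, and $z^n\to z$ uniformly. Let $X^n$ be any admissible solutions for $(Q^n,\kappa^n,z^n)$. Then $d(\nu^n_t,\nu^z_t)\to0$ for each $t\in\mathcal T(z)$.*

*Proof.* (a) By (14), any admissible solution satisfies $U^{z-\varepsilon}\le U\le U^{z+\varepsilon}$. By (15), its flow equals $\nu^z$ on the dense set $\mathcal T(z)$, and hence everywhere by right-continuity.

For $t<s\in\mathcal T(z)$, (14) gives $\hat L^z_t\le L_s^{z-\varepsilon}$. Letting $\varepsilon\downarrow0$ and then $s\downarrow t$ gives $\hat L_t^z\le L_t^z$, so the solution is physical. Continuity follows from (15) and $U^z_t\le U^z_{t-}\le U_t^{z+\varepsilon}$.

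(b) It suffices to argue along subsequences. We may therefore couple the inputs so that $\sum_n\mathsf E\|w^n-w\|<\infty$. Then $w^n\to w$ a.s., and $\sup_n\|X^n\|$ is integrable by (9). Fix $\varepsilon>0$.

*Lower bound.* Apply Lemma 2 to $X^n$ and $X'=X^{z-\varepsilon}$, with $t_0=0$ and $\mathcal N=\{\|w^n-w\|>\varepsilon/2\}$. We may take $\eta,\gamma\to0$. Also $\vartheta\to0$, because $\limsup_n\kappa^n[0,r]\le\kappa[0,r]$ for each $r$, these functions of $r$ are monotone, and $r\mapsto\kappa[0,r]$ is continuous on $[0,T]$. So (ii) holds for large $n$, and
$$\liminf_nU^n_t\ge U_t^{z-\varepsilon}\quad\text{a.s.}$$

*Upper bound.* Let $\theta=\limsup_n\tau^n$ and $X^*=X[\theta,z]$, with loss $L^*$ and $U^*_t=(1+(X_t^*)^+)1_{t<\theta}$. Take variables $Y^n\sim\kappa^n$ and $Y\sim\kappa$, independent of the inputs, with $Y^n\to Y$ a.s. By Fatou's lemma,
$$\liminf_n(\kappa^n*L^n)_t=\liminf_n\mathsf P(\tau^n+Y^n\le t)\ge\mathsf P(\theta+Y<t)=(\kappa*L^*)_{t-}.$$

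Put $u_t=(\limsup_nX^n_t-X^*_{t-})^+$. For all but countably many $s$ we have $\mathsf P(\theta=s)=0$. For such $s$, $X^*_s=X^*_{s-}$ and $\limsup_n(U^n_s-U^*_s)^+\le u_s$ a.s. So (3), (5), (6) and the reverse Fatou lemma give
$$u_t\le K\int_0^t(u_s+\mathsf Eu_s)\,ds .$$
Applying Gronwall's lemma to $\mathsf Eu$, and then pathwise, shows that $u\equiv0$ a.s.

If $t<\theta$, then $X^n_t>0$ for infinitely many $n$, so $X^*_{t-}\ge0$. By right-continuity, $X^*\ge0$ on $[0,\theta)$. By (8), $X[\theta,z+\varepsilon]>0$ there. Now (11) gives $\theta\le\tau^{z+\varepsilon}$, and (8) gives $X^*\le X^{z+\varepsilon}$. Using (14), for $t>0$,
$$\limsup_nU^n_t\le U^*_{t-}\le U^{z+\varepsilon}_{t-}\le U_t^{z+2\varepsilon}\quad\text{a.s.}$$
The claim follows from (15), dominated convergence and (6). ∎

## 4. Almost every path is good

Put $\alpha_0=a(0)\kappa_0$. Consider any solution for $(\Pi,\kappa,z)$ with $\|z\|\le R$, and fix $t\in(0,T)$. Let $\mathcal B=\{\|w\|>t^{-1/2}\}$.

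Use Markov's inequality, (9), and the bound $\kappa((0,t])\le\|k\|_2\sqrt t$. They show that for $e=C\sqrt t$, with $C$ large depending on $R$, and for all $s\le t$,
$$\mathsf P(\mathcal B)\le e,\qquad|a(s)-a(0)|\le e,\qquad|X_s-(w_s+z_s-\alpha_0L_s)|\le e\ \text{ off }\mathcal B.\tag{16}$$

The loss $L_t$ may be much larger than $\sqrt t$. The next lemma shows that a push of order $\sqrt t$ nevertheless reproduces all of these defaults, up to mass $O(\sqrt t)$.

**Lemma 4.** *Suppose $\alpha_0>0$. For each $R$ there is $C_R$ with the following property. Let $X$ be an admissible solution for $(\Pi,\kappa,z)$ and $X'$ a solution for $(\Pi,\kappa,z')$, with the same $w$ and with $\|z\|,\|z'\|\le R$. Then, for $0<t<T$,*
$$z'_t\le\min_{s\le t}z_s-C_R\sqrt t\quad\Longrightarrow\quad\mathsf P(\tau\le t<\tau')\le C_R\sqrt t .$$

*Proof.* Let $H(y)=\mathsf P(w_t\le y)$, $\bar H(y)=\mathsf P(\min_{s\le t}w_s\le y)$ and $v=\int_0^t\sigma^2ds$. The standard Gaussian tail function $\Psi$ satisfies $\Psi(x)\le\frac12\exp(-x^2/2)$ for $x\ge0$. By the reflection principle,
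$$\bar H(y)-H(y)=\mathsf E\,\Psi\big(|\xi-y|/\sqrt v\big)\le\sqrt{\pi v/2}\;H'(y).$$
Enlarge the constant in $e$ so that $e\ge\alpha_0^{-1}\sqrt{\pi v/2}$.

Put $\underline z=\min_{s\le t}z_s$ and $c=-\underline z+(3\alpha_0+2)e$. Let $y_*$ be the smallest real $y$ with $y-\alpha_0H(y)\ge c$. Equality holds at $y_*$, and minimality gives $\alpha_0H'(y_*)\le1$. Therefore
$$\bar H(y_*)-H(y_*)\le e.\tag{17}$$
Let $F=\{\min_{s\le t}w_s\le y_*\}$ and $\ell=H(y_*)+3e$. Then $y_*=\alpha_0\ell-\underline z+2e$.

We claim that $L_t<\ell$. Otherwise, let $s\le t$ be the first time with $L_s\ge\ell$, so that $L_{s-}\le\ell\le L_s\le1$. By (16), $A_s(\ell)\subset F\cup\mathcal B$. Then (7) and (17) give $\ell\le H(y_*)+2e$, which is false. This proves the claim, and (16) now gives
$$\{\tau\le t\}\subset F\cup\mathcal B .$$

Next let $y'=\alpha_0L'_t-z'_t-e$. By (16) for $X'$, we have $\{w_t\le y'\}\setminus\mathcal B\subset\{\tau'\le t\}$. Hence $H(y')\le L'_t+e$. If $z'_t\le\underline z-(4\alpha_0+3)e$, it follows that
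$$y'-\alpha_0H(y')\ge-z'_t-(1+\alpha_0)e\ge c,$$
so $y'\ge y_*$. Consequently
$$\{\tau\le t<\tau'\}\subset\mathcal B\cup\big(F\setminus\{w_t\le y_*\}\big).$$
By (17), this event has probability at most $2e$. ∎

**Proposition 5.** *For each $t\in(0,T)$, we have $t\in\mathcal T(z)$ for $\mathbb W$-almost every $z$. Hence $\mathbb W$-almost every path is good.*

*Proof.* Fix $t$ and $R$. For small $u\in(0,t\wedge1)$, let
$$\Omega_u=\{z:\|z\|\le R,\ \|z\|_u\le R\sqrt u\}.$$
By Doob's inequality, $\mathbb W(\Omega_u^c)\le C_0/R^2$, with $C_0$ independent of $u$ and $R$. The other constants below may depend on $R$.

Take $z\in\Omega_u$, $0<\varepsilon\le\sqrt u$, and $h\in\mathcal C$ with $0\le h\le1$ and $h(u)\ge(C_{R+2}+2R+2)\sqrt u$. We will apply Lemma 2 on $[t_0,t_1]=[u,t]$ with
$$X=X^{z-\varepsilon},\qquad X'=X^{z+\varepsilon-h},\qquad\mathcal N=\{\tau\le u<\tau'\}.$$
Condition (i) holds by the definition of $\mathcal N$. We bound $\mathsf P(\mathcal N)$ in two cases.

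* If $\alpha_0>0$, Lemma 4 gives $\mathsf P(\mathcal N)\le\eta_u:=C_{R+2}\sqrt u$.
* If $\alpha_0=0$, (16) gives $\mathsf P(\mathcal N)\le\mathsf P(\tau\le u)\le\eta_u:=C\sqrt u+\mathsf P(\min_{s\le u}w_s\le C\sqrt u)$.

In both cases $\alpha_0\eta_u\le C\sqrt u$, and $\eta_u\to0$ as $u\downarrow0$. The second case uses $\xi>0$.

By (9) and integrability of $\|w\|$, we may take $\gamma=\gamma_u\to0$. Further, $D\le C$, $\vartheta=0$ and $\omega\le\|k\|_2\sqrt u$. All these bounds are uniform in $z,\varepsilon,h$. Finally,
$$a(s)\kappa[0,s]\le\alpha_0+C\int_0^s(1+k(r))\,dr.$$

The left side of (ii) is $h(s)-2\varepsilon$. So, for a large constant $M$ and all small $u$, the function
$$h_u(s)=M\,\frac{s\wedge u}{\sqrt u}+M(\eta_u+\gamma_u)\int_0^s(1+k(r))\,dr$$
satisfies both (ii) and the requirements on $h$. Lemma 2 gives $\Phi(\nu'_t)\le\Phi(\nu_t)+\gamma_u$. Letting $\varepsilon\downarrow0$,
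$$\overline\Phi_t(z-h_u)\le\underline\Phi_t(z)+\gamma_u\qquad(z\in\Omega_u).\tag{18}$$

As $u\downarrow0$, we have $\|h_u\|\to0$, while $\|\dot h_u\|_{L^2}$ stays bounded. The Cameron–Martin formula and Cauchy–Schwarz give
$$\mathbb W\{z:z-h_u\in A\}\le C\,\mathbb W(A)^{1/2}$$
for all Borel sets $A$, uniformly in $u$. By Lusin's theorem, $\overline\Phi_t$ is uniformly continuous on compact sets of $\mathbb W$-measure arbitrarily close to one. These facts imply that $\overline\Phi_t(\cdot-h_u)\to\overline\Phi_t$ in $\mathbb W$-probability.

It now follows from (18) that $\mathbb W(\overline\Phi_t>\underline\Phi_t)\le C_0/R^2$. Let $R\to\infty$. The last assertion follows from Fubini's theorem. ∎

## 5. Proof of Theorem 1

In the basic model $Z=\zeta$, so part (c) follows from Lemma 1 and Propositions 3(a) and 5.

For the general case we use Girsanov's theorem under a linear growth condition; see [KS, Corollaries 3.5.14 and 3.5.16]. Suppose that
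$$Z=\zeta+\int_0^\cdot g_s\,ds,\qquad g\text{ progressive},\qquad|g_s|\le C(1+\|\zeta\|_s).\tag{19}$$
Then, under an equivalent measure $\mathbb P^*$, the process $\int dZ/\sigma_0$ is a Brownian motion in the same filtration. By Proposition 5, $Z$ is almost surely good, and each fixed $t\in(0,T)$ lies almost surely in $\mathcal T(Z)$.

Define
$$G_t(z)=a'(t)\big(\kappa*\overline L(z)\big)_t-\int_{[0,t]}\overline\Phi_{t-s}(z)\,m(ds),$$
and consider the equation
$$Z_t=\zeta_t+\int_0^tG_s(Z)\,ds.\tag{20}$$
If $z$ is good, then for almost every $t$, $G_t(z)$ equals the function $g_t$ in (4) computed from $\nu^z$.

Split $a'$ into its positive and negative parts. This gives $G=G^1-G^2$, where each $G^j$ is Borel, $|G^j_t(z)|\le C(1+\|z\|_t)$, and
$$z\le z'\text{ on }[0,t]\quad\Longrightarrow\quad G^j_t(z)\le G^j_t(z').$$
By Gronwall's lemma, every adapted solution of (20) satisfies (19).

The functional $G$ need not be continuous. In the next proof, a maximal function replaces the Lipschitz constant, in the spirit of [CDL].

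**Lemma 6.** *Pathwise uniqueness holds for (20).*

*Proof.* Let $Z,Z'$ be adapted solutions with the same $\zeta$. Define the stopping time $S=\inf\{t:Z_t\ne Z'_t\}\wedge T$. Put $\tilde G=G^1+G^2$ and
$$h^s(t)=\big((t-s)^+\big)^{3/4},\qquad F(s,z)=\int_s^T(r-s)^{-7/8}\tilde G_r(z)\,dr,$$
$$M(s,z)=\sup_{0<\varepsilon\le1}\frac{F(s,z+\varepsilon h^s)-F(s,z-\varepsilon h^s)}{\varepsilon}.$$
By monotonicity the supremum may be taken over rational $\varepsilon$, so $M$ is Borel.

For each $(s,z)$, the function $c\mapsto F(s,z+ch^s)$ is finite and nondecreasing. It is therefore differentiable almost everywhere, and $M(s,z+ch^s)<\infty$ for almost every $c$. By Fubini's theorem, there is a deterministic $c$ such that $M(S,Z+ch^S)<\infty$ almost surely.

The function $h^S$ has a square-integrable derivative. Apply the Cameron–Martin theorem under $\mathbb P^*$, conditionally on $\mathcal F_S$. It shows that $(S,Z+ch^S)$ and $(S,Z)$ have equivalent laws. Hence $M(S,Z)<\infty$ almost surely.

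On $\{S<T\}$, define for small $r>0$
$$\varepsilon_r=\sup_{S<t\le S+r}\frac{|Z_t-Z'_t|}{h^S(t)}.$$
Then $\varepsilon_r>0$ by the definition of $S$. Also $\varepsilon_r\to0$ as $r\downarrow0$, because $Z-Z'$ is Lipschitz.

On $[0,S+r]$, both solutions lie between $Z-\varepsilon_rh^S$ and $Z+\varepsilon_rh^S$. So, for small $r$ and $S<t\le S+r$,
$$|Z_t-Z'_t|\le\int_S^t\big[\tilde G_s(Z+\varepsilon_rh^S)-\tilde G_s(Z-\varepsilon_rh^S)\big]ds\le(t-S)^{7/8}M(S,Z)\,\varepsilon_r .$$
Thus $\varepsilon_r\le r^{1/8}M(S,Z)\,\varepsilon_r$, which is impossible for small $r$. Therefore $S=T$ almost surely. ∎

**Proof of (a).** Equation (20) has a weak solution by Girsanov's theorem. By Lemma 6 and the Yamada–Watanabe theorem [RY, Theorem IX.1.7], it has a strong solution $Z=\Theta(\zeta)$, and every solution has this form.

This $Z$ is almost surely good. So $\nu^Z$ satisfies (3) and (4), and it is physical by Proposition 3(a).

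To check adaptedness, fix $t>0$. Let $y_n$ be the first element of $\mathcal D$ with $\|y_n-Z\|_t<1/n$. Almost surely $t\in\mathcal T(Z)$, and then $\nu_t^{y_n}\to\nu_t^Z$ by (14) and (15). The time $t=0$ is covered by right-continuity. Proposition 3(a) also gives almost sure continuity at each fixed $t>0$.

Conversely, let $\nu$ be any physical solution, and define $Z$ by (4). By (10), $Z$ satisfies (19), so it is almost surely good. Proposition 3(a) gives $\nu=\nu^Z$. Hence $Z$ solves (20), and $\nu=\nu^{\Theta(\zeta)}$. ∎

**Proof of (b).** Let $w^i=\xi^N_i+\int_0^\cdot\sigma\,dW^i$ and $Q^N=\sum_ip_i^N\delta_{w^i}$.

Let $f$ be Lipschitz on $\mathcal C$, and condition on the weights and starting points. The conditional mean of $\langle Q^N,f\rangle$ tends in probability to $\langle\Pi,f\rangle$. Its conditional variance is at most $C\max_ip_i^N$. Applying this to a countable convergence-determining family and to $f=\|\cdot\|$ shows that $W_1(Q^N,\Pi)\to0$ in probability.

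The particle system is a physical solution for $(Q^N,\kappa^N,Z^N)$, where $Z^N$ is defined by (4) from $\kappa^N$ and $\nu^N$. By (10), the pairs $(\zeta,Z^N)$ are tight in $\mathcal C^2$.

Let $(\zeta,Z')$ be a weak limit point. The increments of $\zeta$ after time $t$ are independent of $(\zeta,Z^N)|_{[0,t]}$, and this property passes to the limit. The bound (10), in integrated form, also passes to the limit. So $Z'$ satisfies (19) in the filtration generated by $(\zeta,Z')$, and it is almost surely good.

Use Skorokhod's representation for $(Q^N,\zeta,Z^N)$, extending the space so that it carries copies of the particle systems. By Proposition 3(b) and (9), almost surely $d(\nu^N_t,\nu_t^{Z'})\to0$ boundedly for almost every $t$. Convolution is weakly continuous, so also $\kappa^N*L^N\to\kappa*L^{Z'}$ almost everywhere. Passing to the limit in (4) shows that $Z'$ solves (20). Thus $Z'=\Theta(\zeta)$.

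We have shown that $(\zeta,Z^N)\to(\zeta,\Theta(\zeta))$ in law. The first coordinate does not depend on $N$. Approximating $\Theta$ in $\mathbb W$-probability by continuous maps therefore gives $Z^N\to\Theta(\zeta)$ in probability on the original space. Proposition 3(b), applied along almost surely convergent subsequences, proves both limits in (b).

For solutions of (1) with kernels $\kappa^N$, the same proof applies with $Q^N=\Pi$. ∎

## 6. Proof of Theorem 2

Here $K=0$, $a\equiv\alpha$ and $L=L^\zeta$. Equation (3) reads
$$X=\xi+B+z-\alpha\,\kappa*L,\qquad B=\int_0^\cdot b\,ds+\int_0^\cdot\sigma\,dW .$$
No constant in this section depends on $\kappa$.

**Step 1: a short-time Lipschitz bound.** This step localises the argument of [LS1].

Choose $r_0>0$ and $q<1$ with $\alpha V\le q$ on $(0,r_0)$. Put $\ell_0=r_0/(2\alpha)$, so that $\mathsf P(\xi\le r_0/2)<\ell_0$. Choose $r>0$ and $t_*\in(0,T)$ so small that the variable $Y=r_0/2+2r+\|B\|_{t_*}$ satisfies
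$$\mathsf P(\xi\le Y)<\ell_0,\qquad q':=q+\alpha\|V\|_\infty\mathsf P(Y\ge r_0)<1 .$$

Let $t\le t_*$, $\|z\|_t\le r$, $0<\varepsilon\le r$ and $y=z\pm\varepsilon$. Then $L^y_t<\ell_0$. Indeed, at a first time $s\le t$ with $L^y_s\ge\ell_0$ we would have $A_s(\ell_0)\subset\{\xi\le Y\}$, contrary to (7). For $s\le t$, therefore,
$$L^y_s=\mathsf P(\xi\le M^y_s),\qquad M_s^y:=\max_{u\le s}\big(\alpha(\kappa*L^y)_u-y_u-B_u\big)\le Y .$$

Put $\Delta=\sup_{s\le t}(L_s^{z-\varepsilon}-L_s^{z+\varepsilon})$. Then $0\le M_s^{z-\varepsilon}-M_s^{z+\varepsilon}\le\alpha\Delta+2\varepsilon$. Conditioning on $B$ gives $\Delta\le(q'/\alpha)(\alpha\Delta+2\varepsilon)$. Hence
$$\sup_{s\le t}\big(L_s^{z-\varepsilon}-L_s^{z+\varepsilon}\big)\le C_1\varepsilon.\tag{21}$$

**Step 2: a global Lipschitz bound in mean.** We use a localisation device from [TW]. Let $f(x)=1-x^2/r^2$. Until $\zeta$ leaves $(-r,r)$, put $I_t=\int_0^tf(\zeta_s)^{-2}ds$, so that $I_t\ge t$.

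We have $(f^{-2})''\le Cf^{-4}$ on $(-r,r)$. By Itô's formula, for large $c$ the process
$$e^{-cI_t}f(\zeta_t)^{-2}+\int_0^te^{-cI_s}f(\zeta_s)^{-4}ds$$
is a nonnegative local supermartingale before the exit time. It is therefore almost surely bounded. So $I$ reaches the value $t_*$ at a time $S\le t_*$ before the exit, and $\mathbb E\int_0^Sf(\zeta_s)^{-4}ds\le e^{ct_*}$.

Thus $\psi_t=I_{t\wedge S}/t_*$ is adapted and nonnegative, equals $1$ on $[S,T]$, and satisfies $\mathbb E\int_0^T\dot\psi_t^2\,dt<\infty$.

For $\varepsilon\le r$, let $h=(2\alpha C_1+2)\varepsilon\psi$. For each fixed path $\zeta$, apply Lemma 2 with $t_0=S$ and $\mathcal N=\{\tau^{\zeta-\varepsilon}\le S<\tau^{\zeta+\varepsilon}\}$ to the two pairs
$$(X,X')=(X^{\zeta-\varepsilon},X^{\zeta-h})\qquad\text{and}\qquad(X,X')=(X^{\zeta+h},X^{\zeta+\varepsilon}).$$

In both cases $\tau\ge\tau^{\zeta-\varepsilon}$ and $\tau'\le\tau^{\zeta+\varepsilon}$ by (14), so (i) holds. By (21), $L-L'\le C_1\varepsilon$ on $[0,S]$, we have $\omega\le C_1\varepsilon$, and we may take $\eta=C_1\varepsilon$. Then (ii) holds with $\delta=\varepsilon$. Hence $L\le L'+C_1\varepsilon$ at all times, for both pairs. Adding these inequalities gives
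$$L_t^{\zeta-\varepsilon}-L_t^{\zeta+\varepsilon}\le R_t(\varepsilon):=L_t^{\zeta-h}-L_t^{\zeta+h}+2C_1\varepsilon .$$

Since $h$ is adapted, the laws of $\zeta\pm h$ have relative entropy at most $\frac12\mathbb E\int_0^T\dot h^2/\sigma_0^2\,dt\le C\varepsilon^2$ with respect to $\mathbb W$ [Le, Proposition 1]. By Pinsker's inequality, they are within $C\varepsilon$ of $\mathbb W$ in total variation.

For $t>0$, Proposition 5 shows that $L_t^z$ agrees $\mathbb W$-almost everywhere with the Borel function $\overline L_t(z)\in[0,1]$. Therefore
$$\mathbb ER_t(\varepsilon)\le C\varepsilon.\tag{22}$$
For $\varepsilon>r$, put $R_t(\varepsilon)=1$. Then (22) still holds.

**Step 3: comparison with the particles.** Regard solutions as functions of $w$, and events as subsets of $\mathcal C$. Put $\eta=\varepsilon/(2\alpha)$. We use the following barrier argument; compare [BFH, Lemma 2.1].

*Let $X$ be admissible for $(Q,\kappa,y)$, and let $X'$ be a solution for $(Q',\kappa,y-\varepsilon)$. Suppose that*
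$$Q(A_t(\ell))\le Q'(\tau'\le t)+\eta$$
*whenever $L_{t-}\le\ell\le L_t$ and $A_t(\ell)\subset\{\tau'\le t\}$. Then $L\le L'+2\eta$.*

Suppose not, and let $t=\inf\{s:L_s>L'_s+2\eta\}$ and $\ell=L'_t+2\eta$. Then $L_{t-}\le\ell\le L_t$. Since $2\alpha\eta=\varepsilon$, we have $X'\le X$ on $[0,t)$ and $X'_t\le X_{t-}-\alpha\kappa_0(\ell-L_{t-})$. So $A_t(\ell)\subset\{\tau'\le t\}$. Now (7) gives $\ell\le L'_t+\eta$, a contradiction.

Condition on $\zeta=z$. Then $Q^N$ is the empirical measure of $N$ independent samples from $\Pi$. Consider two families of sets:

* the sets $A_t(\ell)$ of the solution $X^{z+\varepsilon}$, with $L^{z+\varepsilon}_{t-}\le\ell\le L_t^{z+\varepsilon}$;
* the sets $\{\tau^{z-\varepsilon}\le t\}$.

The first family is increasing and right-continuous in the parameter $t+\ell$, and the second in $t$. So each consists of sublevel sets of a single real random variable. By the Dvoretzky–Kiefer–Wolfowitz inequality, $|Q^N-\Pi|\le\eta$ on both families, except with probability at most $4e^{-2N\eta^2}$.

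When this bound holds, apply the barrier argument to the pairs ($X^{z+\varepsilon}$, particles) and (particles, $X^{z-\varepsilon}$). It gives
$$L^{z+\varepsilon}-\varepsilon/\alpha\le L^N\le L^{z-\varepsilon}+\varepsilon/\alpha .$$
Also $L^{z+\varepsilon}\le L^z\le L^{z-\varepsilon}$. Hence $|L^N_t-L_t|\le R_t(\varepsilon)+\varepsilon/\alpha$.

Take $\varepsilon_j=j/\sqrt N$, and use the least $j\ge1$ for which the empirical bound holds. Given $\zeta$, this index is at least $j$ with probability at most $4e^{-(j-1)^2/(2\alpha^2)}$. By (22),
$$\mathbb E|L^N_t-L_t|\le\sum_{j\ge1}4e^{-(j-1)^2/(2\alpha^2)}\big(\mathbb ER_t(\varepsilon_j)+\varepsilon_j/\alpha\big)\le CN^{-1/2}.\qquad∎$$

## References

* [BFH] T. Blore, D. G. M. Flynn, B. Hambly, *Particle systems and the supercooled Stefan problem: long time behaviour and fluctuations*, arXiv:2611.17200.
* [BH] T. Blore, B. Hambly, *A transform approach to the supercooled Stefan problem*, arXiv:2609.24297.
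* [CDL] G. Crippa, C. De Lellis, *Estimates and regularity results for the DiPerna–Lions flow*, J. Reine Angew. Math. 616 (2008).
* [CRS] C. Cuchiero, S. Rigger, S. Svaluto-Ferro, *Propagation of minimality in the supercooled Stefan problem*, Ann. Appl. Probab. 33 (2023).
* [DIRT] F. Delarue, J. Inglis, S. Rubenthaler, E. Tanré, *Particle systems with a singular mean-field self-excitation. Application to neuronal networks*, Stochastic Process. Appl. 125 (2015).
* [DNS] F. Delarue, S. Nadtochiy, M. Shkolnikov, *Global solutions to the supercooled Stefan problem with blow-ups: regularity and uniqueness*, Probab. Math. Phys. 3 (2022).
* [GP] I. Gyöngy, É. Pardoux, *On quasi-linear stochastic partial differential equations*, Probab. Theory Related Fields 94 (1993).
* [HLS] B. Hambly, S. Ledger, A. Søjmark, *A McKean–Vlasov equation with positive feedback and blow-ups*, Ann. Appl. Probab. 29 (2019).
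* [HPRRS] B. Hambly, A. Petronilia, C. Reisinger, S. Rigger, A. Søjmark, *Contagious McKean–Vlasov problems with common noise: from smooth to singular feedback through hitting times*, arXiv:2307.10800.
* [HS] B. Hambly, A. Søjmark, *An SPDE model for systemic risk with endogenous contagion*, Finance Stoch. 23 (2019); arXiv:1801.10088.
* [KS] I. Karatzas, S. Shreve, *Brownian Motion and Stochastic Calculus*, 2nd ed., Springer, 1991.
* [Le] J. Lehec, *Representation formula for the entropy and functional inequalities*, Ann. Inst. H. Poincaré Probab. Statist. 49 (2013).
* [LS1] S. Ledger, A. Søjmark, *Uniqueness for contagious McKean–Vlasov systems in the weak feedback regime*, Bull. London Math. Soc. 52 (2020).
* [LS2] S. Ledger, A. Søjmark, *At the mercy of the common noise: blow-ups in a conditional McKean–Vlasov problem*, Electron. J. Probab. 26 (2021).
* [LS3] S. Ledger, A. Søjmark, *The supercooled Stefan problem with transport noise: weak solutions and blow-up*, arXiv:2409.20421.
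* [MS] S. Mustapha, M. Shkolnikov, *Well-posedness of the supercooled Stefan problem with oscillatory initial conditions*, Electron. J. Probab. 29 (2024).
* [Mu] S. Muñoz, *Free boundary regularity and well-posedness of physical solutions to the supercooled Stefan problem*, preprint.
* [RY] D. Revuz, M. Yor, *Continuous Martingales and Brownian Motion*, 3rd ed., Springer, 1999.
* [TW] A. Thalmaier, F.-Y. Wang, *Gradient estimates for harmonic functions on regular domains in Riemannian manifolds*, J. Funct. Anal. 155 (1998).
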